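\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ai}{\operatorname{Ai}}

\begin{document}

\title{Super-Exponential Merging of Smooth Vortex Patches on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of vortex patches for the two-dimensional Euler equations. A smooth patch stays smooth for all time, but it may degenerate as $t\to\infty$. Super-exponential degeneration was obtained by Denisov with the help of an external strain, and by Kiselev--Li with the help of a solid wall. We show that it occurs with neither. We construct a $C^\infty$ patch on the torus that converges to the Bahouri--Chemin cross. The distance between its two boundary curves is $\exp(-(1+o(1))t^2/2\pi^2)$, and their maximal curvature is comparable to the reciprocal of this distance. We also prove that the resulting rate of convergence to the cross is the fastest possible among bounded solutions, constant included. Reversing time shows that the cross is nonlinearly unstable.

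The construction adapts the productive window and the front migration of Bang--Cheskidov. The new ingredient is a feedback which keeps the window supplied: thin layers of displaced vorticity carry circulation to small scales, and this circulation displaces new layers at large scales. In the logarithm of the distance to a corner, the feedback is a wave equation with a destabilizing potential, and the solution follows its Airy ground state.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We work with the incompressible Euler equations on $\T^2=(\R/2\pi\Z)^2$, written for the vorticity:
\begin{equation}\label{eq:euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad
u=\nabla^\perp\psi:=(\partial_2\psi,-\partial_1\psi),\qquad \psi=\cG*\omega .
\end{equation}
Here $\omega$ has mean zero and $\cG$ is the Green function of $-\Delta$. By Yudovich's theorem \cite{Yudovich}, bounded initial vorticity gives a unique bounded solution for all $t\in\R$. This solution conserves the kinetic energy and the distribution function of $\omega$.

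If $\omega_0$ takes one value on a set $\Omega_0$ and another on its complement, the solution keeps this form and is called a \emph{vortex patch}. We will use the global regularity theorem of Chemin \cite{Chemin}; see also \cite{BertozziConstantin} and \cite[Chapter 8]{MajdaBertozzi}.
\begin{itemize}
\item[(P)] If $\partial\Omega_0$ consists of finitely many disjoint simple closed curves of class $C^{m,\alpha}$, with $m\ge1$ and $0<\alpha<1$, then so does $\partial\Omega_t$ for every $t$. If the curves are $C^\infty$, they move smoothly in time.
\end{itemize}
These references treat the plane. Their proofs apply on $\T^2$, since $\cG(z)+\frac1{2\pi}\log|z|$ is smooth near $z=0$.

\subsection{Small Scales for Vortex Patches}
The bounds behind (P) are double exponential in time. They allow two pieces of the boundary to merge, and corners to form, as $t\to\infty$. Whether this happens, and how fast, is the patch version of the problem of vorticity gradient growth.

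Fast degeneration is known in two settings. Kiselev and Li \cite{KiselevLi}, building on Kiselev--\v Sver\'ak \cite{KiselevSverak}, obtained double exponential growth of curvature for patches attached to a solid wall. Denisov \cite{DenisovPatch} made two patches merge and form corners at a double exponential rate, after adding a regular external strain to the velocity. This leaves the following question.
\begin{quote}
\emph{Can smooth, disjoint patch boundaries merge and form corners at a super-exponential rate under the Euler equations alone?}
\end{quote}
With no wall and no strain, perimeter growth for all time can be obtained from twisting \cite{DEJ}, but we know of no earlier example of super-exponential degeneration.

The picture for continuous vorticity is similar. On the torus, Denisov \cite{DenisovSuper} proved superlinear gradient growth and Zlato\v s \cite{Zlatos} proved exponential growth for $C^{1,\alpha}$ vorticity. On the plane, Chen and Zhang \cite{ChenZhang} recently obtained almost exponential growth with finite energy. Their double exponential example has unbounded initial velocity and strain.

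\subsection{The Bahouri--Chemin Cross}
The natural end state of a merger is the stationary patch of Bahouri and Chemin \cite{BahouriChemin}. After a rotation by $45^\circ$ it reads
\[
\bar\omega=\sgn\Theta,\qquad \Theta(z)=\cos z_1-\cos z_2 .
\]
We call it the \emph{cross}. Its boundary consists of the two diagonals, which meet at the hyperbolic points $0$ and $P=(\pi,\pi)$. At distance $e^{-k}$ from either point the strain is $\frac2\pi k+O(1)$, because all larger scales contribute with the same sign.

Denisov \cite{DenisovFinite} perturbed the cross to obtain double exponential gradient growth on long but finite time intervals. Elgindi and Huang \cite{ElgindiHuang} showed that it is a limit of smooth steady states, so closeness to the cross does not by itself create small scales.

\subsection{Bang--Cheskidov's Productive Window}
Hyperbolic flows tend to destroy the structures that drive them, by flattening the vorticity onto the outgoing direction. Bang and Cheskidov \cite{BangCheskidov} overcame this self-slowdown in their proof of ill-posedness for the axisymmetric Euler equations in Lorentz spaces. As in Kim--Jeong \cite{KimJeong}, they superpose vortex rings on many scales, and each ring is strained mainly by the larger ones.

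Their key idea is to place the rings in a steep cone around the \emph{incoming} direction. The flow then strengthens the influence of a ring for a long while before flattening it. They call this period the productive window. The front separating productive rings from flattened ones migrates toward larger scales, and the resulting growth improves without bound as the cone steepens.

In \cite{BangCheskidov} the steep vorticity is part of the data and is used once. A statement about all times needs a permanent supply. We will find one in the arms of the cross.

\subsection{Initial Data and Main Results}
Given a $2\pi$-periodic function $f:\R\to(0,\pi)$ with mean $\pi/2$, let
\begin{equation}\label{eq:patch}
\omega_f=1-2\cdot\mathbf 1_{\Omega_f},\qquad
\Omega_f=\{z\in\T^2:\ -f(-z_1)<z_2<f(z_1)\}.
\end{equation}
The set $\Omega_f$ is a band bounded by two disjoint graphs. The cross is the degenerate case in which $f$ is the triangle wave $\bar f(x)=\arccos(\cos x)$. Let $-\nu=-2.338\ldots$ be the largest zero of the Airy function $\Ai$.

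\begin{theorem}[Super-exponential merging]\label{thm:merge}
There is a smooth function $f:\T\times[0,\infty)\to(0,\pi)$ such that $\omega(t)=\omega_{f(\cdot,t)}$ solves \eqref{eq:euler}, and $\rho(t):=f(0,t)$ satisfies
\begin{equation}\label{eq:rate}
\log\rho(t)=-\frac12\Big(\frac t\pi\Big)^2+\Big(\frac{3\nu}2+o(1)\Big)\Big(\frac t\pi\Big)^{4/3}
\qquad\text{as }t\to\infty .
\end{equation}
Moreover, there are $c,C>0$ such that for all $t\ge0$:
\begin{enumerate}
\item the distance between the two boundary curves lies between $c\rho$ and $C\rho$;
\item their maximal curvature lies between $c/\rho$ and $C/\rho$;
\item $\|f-\bar f\|_{L^\infty}\le C\rho$ and $c\rho^2\le\|\omega-\bar\omega\|_{L^1}\le C\rho^2\log^2\rho$.
\end{enumerate}
\end{theorem}

In particular $t^{-2}\log\|\omega(t)-\bar\omega\|_{L^1}\to-1/\pi^2$. This cannot be improved.

\begin{theorem}[Optimality]\label{thm:optimal}
Every bounded solution $\omega\not\equiv\bar\omega$ of \eqref{eq:euler} satisfies
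\[
\liminf_{t\to\infty}\ t^{-2}\log\|\omega(t)-\bar\omega\|_{L^1}\ge-\frac1{\pi^2}.
\]
\end{theorem}

Theorem \ref{thm:optimal} assumes neither symmetry nor regularity. It shows that double exponential convergence to the cross is impossible without forcing.

The map $\omega(z_1,z_2,t)\mapsto\omega(-z_1,z_2,-t)$ preserves \eqref{eq:euler} and fixes $\bar\omega$. Hence Theorem \ref{thm:merge} has the following consequence.

\begin{corollary}[Instability of the cross]
There are $\delta>0$ and smooth patches at $L^1$ distance $\varepsilon\to0$ from $\bar\omega$ that reach distance $\delta$ at time $(\pi+o(1))\sqrt{\log(1/\varepsilon)}$.
\end{corollary}

\begin{remark}
Our results concern patches on the torus. We do not treat compactly supported patches in the plane, or continuous vorticity. Theorem \ref{thm:optimal} does not exclude double exponential curvature growth by a different mechanism.
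\end{remark}

\subsection{Main Idea: Feeding the Productive Window}\label{sec:idea}
This subsection is heuristic. We describe the reversed solution, in which a neck of width $\rho\approx e^{-K}$ opens at the origin. Parametrize the upper curve by the signed logarithmic distance $y$ from the neck. The incoming arm is $y<0$ and the outgoing arm is $y>0$. Let $A\,dy$ be the area between the curve and the cross.

The displaced vorticity on the incoming arm forms extremely steep layers. They play the role of the steep rings in \cite{BangCheskidov}, and the neck plays the role of the front. The outer scales produce the strain $S=\frac2\pi(K-|y|)$, which carries the layers inward. While a layer moves inward it is productive, since it adds circulation to smaller and smaller discs. At the neck it turns over, and it leaves flattened along the outgoing arm.

The circulation inside a disc rotates the arms at the edge of that disc. On the incoming arm this creates a new steep layer of the same sign. We will prove that, up to lower order terms,
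\[
\partial_tA+S\,\partial_yA=-\frac4\pi G,\qquad G(y)=\frac12\int_{-y}^yA .
\]
Taking even and odd parts gives
\[
\partial_t^2G\approx\partial_y(S^2\partial_yG)+\frac4\pi S\,G,\qquad G(0)=0 .
\]
The largest growth rate is $\Lambda\approx\frac2\pi\sqrt{2K}$. Since $A$ is of order $\rho^2$ at the neck, the front migrates according to $\dot K\approx-\Lambda/2$. This gives $K\approx t^2/2\pi^2$.

Two points need care. First, the potential is linear in $y$, so the top mode is an Airy function of width $K^{2/3}$. Its growth rate exceeds the next one only by an amount of order $K^{1/6}$. This suffices because the neglected terms act at a rate bounded by a power of $\log K$.

Second, the boundary is regular only if the neck stays open, and the top mode is smaller at the neck than in the bulk by a factor $K^{-1/6}$. We resolve the neck by combining two energies with an integration along the incoming characteristic.

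\subsection{Comparison with Earlier Arguments}
From \cite{BangCheskidov} we take the use of steep incoming vorticity, the migrating front, and the plan of transferring a reduced model to the Euler equations by a bootstrap on solutions with finitely many active scales. We do not use their estimates. Their model is triangular, with large scales acting on small ones. Ours needs both directions, and a spectral gap replaces their monotonicity.

Outer-region dominance in two dimensions goes back to \cite{BahouriChemin,KiselevSverak}. The polar expansion in Lemma \ref{lem:cross} follows Elgindi--Jeong \cite{ElgindiJeong}. Obtaining a solution with prescribed asymptotics from uniform estimates and compactness is a standard device; see Merle \cite{Merle}. The functional in Section \ref{sec:optimal} is of the type used in stability theory for patches \cite{WanPulvirenti}.

\subsection{Notation Conventions}
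We fix an integer $m\ge2$. Constants $c,C$ may depend on $m$ but not on $K$ or $t$, and $a\asymp b$ means $cb\le a\le Cb$. Throughout, $K$ is large in terms of $m$, and $o(1)$ refers to $K\to\infty$ unless stated otherwise. Points of $\T^2$ are denoted by $z$, and $x$ is the variable of $f$. For a function $F$ of the variable $y$ we write
\[
|F|_{j,y}=\|F\|_{C^{j,1/2}([y-1,y+1])}.
\]

\subsection{Outline of the Paper}
Section \ref{sec:BS} expands the velocity on the boundary of a patch close to the cross. Section \ref{sec:merge} proves Theorem \ref{thm:merge}, and Section \ref{sec:optimal} proves Theorem \ref{thm:optimal}. Two auxiliary lemmas are proved in Appendix \ref{app}.

\section{Outer-Region Dominance Near the Cross}\label{sec:BS}

There is no time dependence in this section.

\subsection{The Stream Function of the Cross}
Let $\bar\psi=\cG*\bar\omega$ and $\bar u=\nabla^\perp\bar\psi$.

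\begin{lemma}\label{lem:cross}
We have $\bar\psi=\Sigma\,\Theta$ with $\Sigma\ge\frac12$. For $0<|z|\le4$,
\[
\Sigma=\frac2\pi\log\frac1{|z|}+O(1),\qquad
\bar u=\frac2\pi\log\frac1{|z|}\,(z_2,z_1)+O(|z|),\qquad
|\nabla\bar u|\le C\log\frac8{|z|}.
\]
On the diagonals within this region, $\bar u=\Sigma\,(\sin z_2,\sin z_1)$ and $|(z\cdot\nabla)^j\Sigma|\le C_j$ for $j\ge1$.
\end{lemma}

\begin{proof}
The function $\bar\psi$ is odd across both diagonals. Since $-\Delta\Theta=\Theta$ and $|\Theta|\le2$, the maximum principle in each cell gives $\Sigma\ge\frac12$.

In the disc $|z|<\sqrt2\,\pi$ we have $\bar\omega=-\sgn\cos2\theta$, where $\theta$ is the polar angle. The function $\frac4\pi\cos2\theta-\sgn\cos2\theta$ contains only the harmonics $\cos6\theta,\cos10\theta,\dots$. So it equals $-\Psi''-4\Psi$ for some $\Psi\in C^{1,1}$ that is odd across the diagonals. Since $\Delta(|z|^2\log|z|\cos2\theta)=4\cos2\theta$,
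\[
\bar\psi=\frac1\pi(z_2^2-z_1^2)\log\frac1{|z|}+|z|^2\Psi(\theta)+H(z)
\]
with $H$ harmonic in the disc. Being odd across the diagonals, $H$ is a smooth multiple of $z_2^2-z_1^2$. Finally, $2\Theta/(z_2^2-z_1^2)$ is smooth and positive on $|z|\le4$ and equals $1+O(|z|^2)$. All claims follow.
\end{proof}

\subsection{Logarithmic Coordinates and Admissible Graphs}
We consider smooth $f:\R\to(0,\pi)$ with
\begin{equation}\label{eq:sym}
f(x+\pi)=\pi-f(x).
\end{equation}
Then $\omega_f(-z)=\omega_f(z)$ and $\omega_f(z_1+\pi,\pi-z_2)=-\omega_f(z)$. The Euler flow preserves both symmetries, by uniqueness. Suppose that $\rho=f(0)$ is small, and set
\[
r(x)=\sqrt{\sin^2x+\rho^2},\qquad y(x)=\int_0^x\frac{dx'}{r(x')},\qquad Y=y(\pi/2),\qquad K=Y+1 .
\]
We regard functions of $x$ as functions of $y$. For $|y|\le Y$ define
\[
k=K-|y|,\qquad S=\frac2\pi k .
\]
On this interval $y=\operatorname{arsinh}(x/\rho)+O(x^2)$. Also $x_y=r$ and $r_y=\sin x\cos x$. Hence
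\begin{equation}\label{eq:r}
r\asymp\rho e^{|y|}\asymp e^{-k},\qquad |\partial_y^jx|+|\partial_y^jr|\le C_jr\quad(j\ge0).
\end{equation}
We use three parameters and two weights:
\begin{gather*}
L=\log K,\qquad \ell=K^{1/2},\qquad b=(K^2/2)^{1/3},\\
w=\Big(1+\frac{|y|}\ell\Big)\Big(1+\frac{|y|}b\Big)^{-3/2},\qquad w_1=\frac w\ell+\frac1k .
\end{gather*}
For $b\le|y|\le Y$ we have $w\asymp(K/|y|)^{1/2}$. It follows that
\begin{equation}\label{eq:weights}
c\le w\le C\min\{K^{1/6},k\},\qquad \int_{-Y}^Yw^2\le CKL,\qquad \int_{-Y}^Yw_1^2\le CL .
\end{equation}
Finally, let $\gamma(x)=(x,f(x))$, $\bar\gamma(x)=(x,\bar f(x))$, $\eta=f-\bar f$, and
\[
A=\Theta\circ\gamma=\cos x-\cos f,\qquad G(y)=\frac12\int_{-y}^yA\,dy' .
\]
By \eqref{eq:sym}, $A(y+2Y)=-A(y)$.

\begin{definition}
We call $f$ \emph{admissible} if \eqref{eq:sym} holds and, for $|y|\le Y$,
\begin{equation}\label{eq:adm}
|A|\le L\rho^2w,\qquad |A_y|_{m-1,y}\le L^2\rho^2w_1 .
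\end{equation}
\end{definition}

\begin{lemma}[Geometry]\label{lem:geom}
If $f$ is admissible, then for $|y|\le Y$:
\begin{enumerate}
\item[(a)] $|A|_{m,y}\le C\rho^2e^{|y|/2}$;
\item[(b)] $f\asymp\sin f\asymp r$, $\ |f|_{m,y}\le Cr$, and $|r^{-1}\sin f-1|_{m,y}\le Ce^{-|y|}$;
\item[(c)] $r|\eta|\asymp|A|$ and $|r\eta-A|\le C\rho^2e^{-|y|/2}$. If $|y|\ge2$, then $r|\eta|_{m,y}\le C|A|_{m,y}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $A(0)=1-\cos\rho$. For $|y|\le K^{1/4}$, the second bound in \eqref{eq:adm} gives $|A-A(0)|_{m,y}=o(\rho^2)$. For larger $|y|$ we have $|A|_{m,y}\le K\rho^2\le\rho^2e^{|y|/2}=o(r^2)$. This proves (a), and shows that
\begin{equation}\label{eq:fA}
\sin^2(f/2)=\sin^2(x/2)+A/2\asymp r^2 .
\end{equation}
Part (b) follows from \eqref{eq:r}, \eqref{eq:fA} and $\sin^2f-r^2=2A\cos x-A^2-\rho^2$. For (c), use $A=2\sin\frac{f+\bar f}2\,\sin\frac\eta2$. The factor $\sin\frac{f+\bar f}2$ is comparable to $r$ and equals $r(1+O(e^{-|y|}))$, and $\bar f$ is smooth away from the necks.
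\end{proof}

\subsection{The Velocity on the Boundary}
The nearby part of the boundary is handled by the next lemma, which is proved in Appendix \ref{app}.

\begin{lemma}[Near field]\label{lem:near}
Fix $\chi\in C_c^\infty(-1,1)$ and $M_0>1$. On the set of complex-valued $\beta\in C^{m,1/2}([-1,1])$ with norm at most $M_0$ and $\operatorname{Re}\beta'\ge1/M_0$, the map
\[
\beta\longmapsto\int\chi(s')\,\beta'(s')\log|\beta(\cdot)-\beta(s')|\,ds'
\]
is bounded and Lipschitz with values in $C^{m,1/2}([-1,1])$.
\end{lemma}

Let $u$ and $\psi$ be the velocity and stream function of $\omega_f$, and put
\[
U=u_1\circ\gamma,\qquad N=(u\cdot\nabla\Theta)\circ\gamma=-(u_1\circ\gamma)\sin x+(u_2\circ\gamma)\sin f .
\]
By symmetry, $U(y+2Y)=U(y)$ and $N(y+2Y)=-N(y)$.

\begin{proposition}[Outer strain and inner circulation]\label{prop:BS}
Let $f$ be admissible, and assume that $|G|\le C_0\ell\rho^2w$ on $[-Y,Y]$. Then for $|y|\le Y$, with $C$ depending also on $C_0$,
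\begin{align}
|U-S(y)\sin f|_{m,y}&\le Cr\,(1+\ell e^{-|y|}),\label{eq:U}\\
\big|N+\tfrac4\pi G\big|_{m,y}&\le C\rho^2(Lw+\ell/k),\label{eq:N}\\
\big|\psi(\gamma(x))-\psi(\gamma(-x))-S\,(A(y)-A(-y))\big|&\le C\ell\rho^2w.\label{eq:flux}
\end{align}
In \eqref{eq:U}, $S(y)$ is frozen at the center of the window.
\end{proposition}

\begin{proof}
Fix $y$, and let $x,r,k,S,w$ denote the values at $y$. Put $M=\rho^2(Lw+\ell/k)$. Then $M\le C\ell\rho^2w$, and $|A|_{m,y'}\le CM$ whenever $||y'|-|y||\le2$.

\medskip\noindent\textbf{Step 1: the stream function of the perturbation.}
Let $\xi=\omega_f-\bar\omega$. By Lemma \ref{lem:geom}(c),
\begin{equation}\label{eq:Gamma}
\Gamma:=\int_{|z_1|<|x|}\xi\,dz=-4\int_{-|x|}^{|x|}\eta=-8G(|y|)+O(\rho^2).
\end{equation}
Let $\mathcal R=\{cr\le|z|\le\min(Cr,4)\}$, with constants chosen so that $\mathcal R$ contains a neighborhood of size comparable to $r$ of the arcs of $\gamma$ over the windows at $\pm y$. We claim that
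\begin{equation}\label{eq:osc}
\operatorname*{osc}_{\mathcal R}\,(\psi-\bar\psi-\Gamma\cG)\le CM .
\end{equation}

Consider first the sources $z'$ with $|z_1'|\le\pi/2$, and write $y'=y(z_1')$. On the support of $\xi$ we have $|z_1'|\le|z'|\le Cr(z_1')$. The mass of $|\xi|$ per unit of $y'$ is at most $CL\rho^2w(y')$. For $z,\tilde z\in\mathcal R$, the relevant kernel is
\[
\cG(z-z')-\cG(\tilde z-z')-\mathbf 1_{|y'|<|y|}\,(\cG(z)-\cG(\tilde z)).
\]
If $||y'|-|y||$ exceeds a large constant, the kernel is $O(e^{-||y'|-|y||})$ by the mean value theorem. Otherwise it is bounded by
\[
C+\log_+\frac r{|z_1-z_1'|}+\log_+\frac r{|\tilde z_1-z_1'|},
\]
whose integral in $y'$ over that range is bounded. Since $w(y')\le Cwe^{||y'|-|y||/2}$, these sources contribute $O(L\rho^2w)$.

The remaining sources lie in the strip around $P$. Their total signed mass is $8G(Y)+O(\rho^2)=O(\ell\rho^2)$. If this mass were placed at $P$, it would contribute $O(\ell\rho^2r)$, which is $O(\ell\rho^2/k)$. The oscillation of $\cG(\cdot-z')-\cG(\cdot-P)$ on $\mathcal R$ is $O(r\,r(z_1'))$, apart from an integrable logarithm when both $r$ and $r(z_1')$ are of order one. So the error in moving the mass to $P$ is $O(L\rho^2)$. This proves \eqref{eq:osc}.

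By Lemma \ref{lem:cross}, $\bar\psi(\gamma(\pm x))=(S+O(1))A(\pm y)$. The oscillation of $\cG$ on $\mathcal R$ is bounded. Hence \eqref{eq:flux} follows from \eqref{eq:Gamma} and \eqref{eq:osc}.

\medskip\noindent\textbf{Step 2: separating the near field.}
Cover the window by a bounded number of intervals $I=[x_0-c_1r,x_0+c_1r]$. Let $D$ be the disc of radius $c_2r$ centered at $\gamma(x_0)$. We choose $c_1\ll c_2\ll1$ so that $D\subset\mathcal R$, $D$ misses the lower boundary curve, and $\gamma(I)\subset\frac14D$. Let $\chi$ be a cutoff at scale $c_2r$ that equals one on $[x_0-c_2r,x_0+c_2r]$. Define
\[
u^{\rm near}(z)=-\frac1\pi\int\chi(x')\,\gamma'(x')\log\frac{|z-\gamma(x')|}r\,dx',\qquad u^{\rm far}=u-u^{\rm near}.
\]
In $D$ we have $\Delta u=-2\gamma'(z_1)\,\delta(z_2-f(z_1))$, so $u^{\rm far}$ is harmonic there. By the mean value property, a harmonic function and its scaled derivatives are controlled on $\frac12D$ by its averages against radial bumps of size comparable to $r$. Integrating by parts and using \eqref{eq:osc}, we see that
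\begin{equation}\label{eq:avg}
\text{such averages of }\ u-\bar u-\Gamma\nabla^\perp\cG\ \text{ are }O(M/r).
\end{equation}
In Steps 3 and 4, $O(\cdot)$ for a function on $I$ refers to its $C^{m,1/2}$ norm in $y$, and $x$ is the running variable on $I$. Let $y_*$ be a large constant.

\medskip\noindent\textbf{Step 3: the neck, $|y|\le y_*$.}
Here $r\asymp\rho$, $\Gamma=O(\rho^2)$ and $M\le CL\rho^2$. By Lemma \ref{lem:cross} and \eqref{eq:avg}, the averages of $u^{\rm far}-S(z_2,z_1)$ are $O(L\rho)$. Lemma \ref{lem:near}, after rescaling, gives $u^{\rm near}\circ\gamma=O(\rho)$. Hence
\[
u\circ\gamma=S\,(f,x)+O(L\rho).
\]
This gives \eqref{eq:U}. Since $x\sin f-f\sin x=O(\rho^4)$ and $G=O(\rho^2)$, it also gives \eqref{eq:N}.

\medskip\noindent\textbf{Step 4: the arms, $|y|\ge y_*$.}
Now $|\eta|_{m,y}\le C\min\{M/r,\,re^{-|y|}\}$, so $\bar\gamma(I)\subset\frac12D$. Define $\bar u^{\rm near}$ and $\bar u^{\rm far}$ from $\bar\gamma$ with the same cutoff. We compare three pairs of terms.
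\begin{itemize}
\item By Lemma \ref{lem:near}, $u^{\rm near}\circ\gamma-\bar u^{\rm near}\circ\bar\gamma=O(M/r)$.
\item The field $\bar u^{\rm far}-S(z_2,z_1)$ is harmonic and $O(r)$ in $D$. Hence $\bar u^{\rm far}\circ\gamma-\bar u^{\rm far}\circ\bar\gamma=(S\eta,0)+O(M/r)$.
\item The average of $\log|\cdot-z'|$ against a bump is Lipschitz in $z'$ with constant $C/r$. So the averages of $u^{\rm near}-\bar u^{\rm near}$ are $O(M/r)$. By \eqref{eq:avg}, $(u^{\rm far}-\bar u^{\rm far}-\Gamma\nabla^\perp\cG)\circ\gamma=O(M/r)$.
\end{itemize}
Writing $\Sigma$ for $\Sigma\circ\bar\gamma=S+O(1)$, we obtain
\begin{equation}\label{eq:ugamma}
u\circ\gamma=\Sigma\,(\sin\bar f,\sin x)+(S\eta,0)+\Gamma\,\nabla^\perp\cG\circ\gamma+O(M/r).
\end{equation}
We have $\sin f-\sin\bar f=\eta\,(1+O(r^2))$ and $Sr^2\le C$. Also $(|\Gamma|+M)/r^2\le C\ell we^{-2|y|}\le C\ell e^{-|y|}$. So the first component of \eqref{eq:ugamma} gives \eqref{eq:U}.

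The first two terms of \eqref{eq:ugamma} contribute to $N$ the amount
\[
\sin x\,\big[\Sigma(\sin f-\sin\bar f)-S\eta\big]=O(M).
\]
Since $\nabla^\perp\cG=(-z_2,z_1)/(2\pi|z|^2)+O(|z|)$, the third term contributes
\[
\frac\Gamma{2\pi}\Big(\frac{f\sin x+x\sin f}{x^2+f^2}+O(r^2)\Big)
=\frac\Gamma{2\pi}\big(\sgn y+O(r^2+e^{-|y|})\big).
\]
Here $|\Gamma|e^{-|y|}\le C\rho^2$ by Lemma \ref{lem:geom}(a), and $|\Gamma|r^2\le C\ell\rho^2/k$ by \eqref{eq:weights}. On the window, $G=G(y)+O(M)$. Thus \eqref{eq:Gamma} gives \eqref{eq:N}.
\end{proof}

\section{Merging}\label{sec:merge}

We construct solutions whose neck opens from an arbitrarily small initial width. At the end we pass to a limit and reverse time.

\subsection{Ansatz and Initial Data}
Norms and inner products without subscript refer to $L^2(0,Y)$. Let $A_e$ and $A_o$ be the even and odd parts of $A$, so that $G_y=A_e$. On $[0,Y]$ define
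\[
Q=-SA_o,\qquad \cL=\partial_yS^2\partial_y+\frac4\pi S,\qquad
\Lambda=\frac2\pi\sqrt{2(K-\nu b)},\qquad \cH=\Lambda^2-\cL .
\]
In the variable $X=y/b$,
\begin{equation}\label{eq:H}
\cH=\frac{8b}{\pi^2}\Big[-\partial_X\Big(1-\frac{bX}K\Big)^2\partial_X+X-\nu\Big].
\end{equation}
The Dirichlet ground state of $-\partial_X^2+X$ on the half-line is $\Phi(X)=\Ai(X-\nu)/\Ai'(-\nu)$. Its eigenvalue is $\nu$, and $\Phi'(0)=1$. We put $\phi(y)=b\,\Phi(y/b)$. Since $\Phi$ decays faster than exponentially,
\begin{equation}\label{eq:phi}
\begin{gathered}
0\le\phi\le C\ell w,\qquad |\phi'|\le C,\qquad \|\phi\|\asymp K,\\
\|\cH\phi\|\le CK^{4/3},\qquad \|\partial_K\phi\|+b\|\partial_K\phi'\|\le C .
\end{gathered}
\end{equation}
For $y\ge K/4$, $\phi$ and its derivatives are smaller than any power of $1/K$.

Our ansatz is $(G,Q)\approx a\,(\phi,\Lambda\phi)$. We define the amplitude and the remainders by
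\begin{equation}\label{eq:ansatz}
a=\frac{\langle\Lambda G+Q,\phi\rangle}{2\Lambda\|\phi\|^2},\qquad
g=\frac Ga-\phi,\qquad h=\frac{Q-\Lambda G}a .
\end{equation}
Then $g(0)=h(0)=0$ and $\langle2\Lambda g+h,\phi\rangle=0$. Let
\[
q(g)=\int_0^Y\Big(S^2g_y^2+\frac8{\pi^2}(y-\nu b)g^2\Big)dy,\qquad
\|g\|_*^2=\int_0^Y\big(S^2g_y^2+(b+y)g^2\big)dy .
\]
Thus $q$ is the quadratic form of $\cH$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}[Spectral gap]\label{lem:gap}
If $g\in H^1(0,Y)$ and $g(0)=0$, then
\[
q(g)\ge c\|g\|_*^2-Cb\,\langle g,\phi\rangle^2/\|\phi\|^2 .
\]
\end{lemma}

We measure the remainder by two energies,
\[
E_1=\|h\|^2+q(g),\qquad E_0=\|2\Lambda g+h\|^2+\|h\|^2+2q(g).
\]
By the orthogonality relation, the negative term in Lemma \ref{lem:gap} is $O(K^{-1/3}\|h\|^2)$. Hence
\begin{equation}\label{eq:coerc}
E_1\asymp\|h\|^2+\|g\|_*^2,\qquad E_0\asymp\|2\Lambda g+h\|^2+E_1\le CK^{1/3}E_1 .
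\end{equation}

We now choose the data. Fix a small $\rho_0$, which determines $y,K,\Lambda$ and $\phi$. Extend $\phi$ oddly, mollify it with an even kernel at unit scale, and cut it off evenly between $|y|=K/4$ and $|y|=K/2$. The result $\tilde\phi$ is smooth and odd. It satisfies $|\tilde\phi^{(j)}|\le C_j/b$ for $j\ge2$, and $|\tilde\phi-\phi|+|\tilde\phi'-\phi'|\le Cb^{-1}e^{-|y|/b}$. With $S_*=2K/\pi$, set
\begin{equation}\label{eq:data}
A_0=a'\Big(\tilde\phi'-\frac\Lambda{S_*}\tilde\phi\Big),\qquad a'=\frac{1-\cos\rho_0}{\tilde\phi'(0)} .
\end{equation}
Then
\begin{equation}\label{eq:data1}
|A_0|\le C\rho_0^2w,\qquad |\partial_yA_0|_{m-1,y}\le C\rho_0^2w_1 .
\end{equation}
As in the proof of Lemma \ref{lem:geom}, formula \eqref{eq:fA} defines a smooth positive function $f_0$ on $[-\frac\pi2,\frac\pi2]$ with $f_0(0)=\rho_0$. It equals $\bar f$ near the endpoints, so it extends smoothly by \eqref{eq:sym}. Note that $f_0$ does not depend on $m$.

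For these data $G=a'\tilde\phi$ and $Q=a'\Lambda(1-y/K)\tilde\phi$. Therefore $a=a'(1+O(K^{-1/3}))$, $\|h\|\le CK^{7/6}$ and $\|g\|_*\le CK$. So initially
\begin{equation}\label{eq:data2}
a=\big(\tfrac12+o(1)\big)\rho_0^2,\qquad E_1\le CK^{7/3},\qquad E_0\le CK^{8/3}.
\end{equation}

\subsection{Roadmap of the Bootstrap Argument}
By (P), the solution with datum $\omega_{f_0}$ is a smooth patch. For a short time it has the form $\omega_{f(\cdot,t)}$ with \eqref{eq:sym}. All the quantities above now depend on time, the coordinate $y$ through $\rho(t)=f(0,t)$.

\medskip\noindent\textbf{Bootstrap bounds.}
We impose
\begin{equation}\label{eq:boot}
f\text{ is admissible},\qquad \tfrac14\le a/\rho^2\le1,\qquad
E_0\le K^{2.68},\qquad E_1+K^{-2/9}E_0\le K^{2.47}.
\end{equation}
The two decimal exponents are slightly larger than $8/3$ and $22/9$. What matters is that the second is less than $5/2$. By \eqref{eq:data1} and \eqref{eq:data2}, all these inequalities are strict at $t=0$.

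\begin{proposition}[Bootstrap improvement]\label{prop:boot}
There is $a_*(m)>0$ with the following property. If \eqref{eq:boot} holds and $a\le a_*(m)$ on $[0,T]$, then all inequalities in \eqref{eq:adm} and \eqref{eq:boot} are strict on $[0,T]$, and
\begin{equation}\label{eq:adot}
\dot a/a=\Lambda+O(L^5).
\end{equation}
\end{proposition}

\noindent\textbf{Logical structure.}
The energy bounds control $G$ pointwise, so Proposition \ref{prop:BS} applies and yields the reduced system (\S\ref{sec:reduced}). The spectral gap improves the energy bounds (\S\ref{sec:energy}). Integration along characteristics improves the other bounds (\S\ref{sec:char}). The hypotheses of Proposition \ref{prop:boot} are in force in these three subsections.

\subsection{The Reduced System}\label{sec:reduced}

\begin{lemma}\label{lem:pointwise}
On $[0,Y]$ we have $|g|\le C\ell w$, and hence $|G|\le C\ell\rho^2w$. For $y\le b$ we have $|g|\le CK^{-0.015}\sqrt{\ell y}$.
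\end{lemma}

\begin{proof}
By \eqref{eq:coerc}, $\|g\|_*^2\le CK^{2.47}$. For $y\le b$, use $g(0)=0$, $S\asymp K$ and the Cauchy--Schwarz inequality. For $b\le y\le K/2$, work on $I=[y/2,y]$:
\[
g(y)^2\le\frac Cy\|g\|_{L^2(I)}^2+2\|g\|_{L^2(I)}\|g_y\|_{L^2(I)}
\le\frac{CK^{2.47}}{K\sqrt y}\le\frac{CK^2}y\le C\ell^2w^2 .
\]
For $y\ge K/2$, admissibility gives $|g_y|\le CL$. If $|g|\ge\ell$ at such a point, then $|g|\ge\ell/2$ on an interval of length $c\ell/L$. This would force $\|g\|_*^2\ge cK^{5/2}/L$, which is false.
\end{proof}

From now on, time derivatives are taken at fixed $y$ unless indicated otherwise.

\begin{lemma}[Reduced system]\label{lem:reduced}
We have $|\dot K|+|\dot\rho|/\rho\le CL^2\ell$ and
\begin{equation}\label{eq:transport}
A_t+VA_y=N,
\end{equation}
where $V\ge cK$ for $|y|\le K/2$ and, for $|y|\le Y$,
\begin{equation}\label{eq:V}
|V-S|\le C(L^2\ell+Ke^{-|y|}),\qquad |V_y|_{m-1,y}\le C(1+Ke^{-|y|}).
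\end{equation}
Moreover, on $[0,Y]$,
\begin{equation}\label{eq:wave}
G_t=Q+R_1,\qquad Q_t=\cL G+R_2,
\end{equation}
with
\begin{equation}\label{eq:R}
\ell\|R_1\|+K\|\partial_yR_1\|+\|R_2\|\le CL^5K^{3/2}\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: the transport equation.}
The graph moves with the fluid. So, at fixed $x$,
\begin{equation}\label{eq:kin}
\partial_tf=-\partial_x(\psi\circ\gamma),\qquad \partial_t|_xA+\frac UrA_y=N .
\end{equation}
By \eqref{eq:U}, $|U|/r\le Ck$. With \eqref{eq:adm}, \eqref{eq:N} and Lemma \ref{lem:pointwise}, this gives
\begin{equation}\label{eq:At}
\big|\partial_t|_xA\big|\le CL^2\ell\rho^2w .
\end{equation}
At $x=0$ we obtain $|\dot\rho|/\rho\le CL^2\ell$. The coordinate moves with velocity
\[
\partial_t|_x\,y=-\frac{\dot\rho}\rho\int_0^y\frac{\rho^2}{r^2}\,dy'=O(L^2\ell)\qquad(|y|\le Y).
\]
This bounds $\dot K$, and gives \eqref{eq:transport} with $V=U/r+\partial_t|_x\,y$. The bounds on $V$ follow from \eqref{eq:U} and Lemma \ref{lem:geom}(b).

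\medskip\noindent\textbf{Step 2: even and odd parts.}
Write
\[
A_t+SA_y=-\tfrac4\pi G+R,\qquad R=\big(N+\tfrac4\pi G\big)-(V-S)A_y .
\]
By \eqref{eq:weights}, \eqref{eq:adm}, \eqref{eq:N} and \eqref{eq:V}, we have $\|R\|_{L^2(-Y,Y)}\le CL^5\ell\rho^2$. Define $R_1$ and $R_2$ by \eqref{eq:wave}. Since $S$ is even and $G$ is odd,
\[
\partial_yR_1=R_e-\tfrac2\pi A_o,\qquad R_2=\tfrac4\pi SA_e-SR_o-\tfrac2\pi\dot KA_o .
\]
As $\|A\|_{L^2(-Y,Y)}\le CL^2\ell\rho^2$, these two terms satisfy \eqref{eq:R}.

\medskip\noindent\textbf{Step 3: conservation of area.}
Integrating the bound on $\partial_yR_1$ would lose too much, so we use the first equation in \eqref{eq:kin}. We have $dy=dx/r$ and $\partial_t|_xA=\sin f\,\partial_tf$. Hence
\[
2\,\partial_t|_xG=\int_{-x}^x\partial_tf\,dx'
+\int_{-y}^y\Big[\Big(1-\frac r{\sin f}\Big)\partial_t|_xA-\frac{\rho\dot\rho}{r^2}A\Big]dy' .
\]
The second integral is $O(L^2\ell\rho^2)$ by Lemma \ref{lem:geom} and \eqref{eq:At}. The first equals $2Q+O(\ell\rho^2w)$ by \eqref{eq:flux}. Passing to fixed $y$ changes $\partial_tG$ by $A_e\,\partial_t|_x\,y=O(L^3\ell\rho^2w)$. Thus $|R_1|\le CL^3\ell\rho^2w$, which completes \eqref{eq:R}.
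\end{proof}

\subsection{Study of the Reduced System}\label{sec:energy}
Admissibility and Lemmas \ref{lem:pointwise} and \ref{lem:reduced} give the rough bounds
\begin{equation}\label{eq:rough}
\|G\|\le CLKa,\qquad K\|G_y\|+\|Q\|\le CL^2K^{3/2}a,\qquad |\dot\Lambda|\le CL^2 .
\end{equation}

\begin{lemma}[Front migration]
Equation \eqref{eq:adot} holds.
\end{lemma}

\begin{proof}
Let $J=\langle\Lambda G+Q,\phi\rangle=2\Lambda\|\phi\|^2a\asymp K^{5/2}a$. By \eqref{eq:wave} and two integrations by parts,
\[
\dot J=\Lambda J-\langle G,\cH\phi\rangle+\langle\Lambda R_1+R_2+\dot\Lambda G,\phi\rangle+\langle\Lambda G+Q,\phi_t\rangle+O(a).
\]
The last term collects the contributions of the endpoint $y=Y$, where $\phi$ is negligible. There are none at $y=0$, where $G=\phi=0$. By \eqref{eq:phi}, \eqref{eq:R} and \eqref{eq:rough}, $\dot J=\Lambda J+O(L^5K^{5/2}a)$. The logarithmic derivative of $\Lambda\|\phi\|^2$ is $O(|\dot K|/K)=o(1)$.
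\end{proof}

\begin{lemma}[Improved energy bounds]
The last two inequalities in \eqref{eq:boot} are strict on $[0,T]$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a damped wave equation.}
Let $\sigma=\dot a/a-\Lambda=O(L^5)$. From \eqref{eq:ansatz} and \eqref{eq:wave},
\[
g_t=h+e_1,\qquad h_t=-2\Lambda h-\cH g+e_2,\qquad (2\Lambda g+h)_t=-\cH g+e_3,
\]
where
\[
e_1=\frac{R_1-\sigma G}a-\phi_t,\qquad
e_2=\frac{R_2-\Lambda R_1-\dot\Lambda G}a-\cH\phi-\sigma h,
\]
and $e_3=2\Lambda e_1+2\dot\Lambda g+e_2$. By \eqref{eq:phi}, \eqref{eq:R} and \eqref{eq:rough},
\begin{equation}\label{eq:e}
\|e_1\|_*+\|e_2\|+\|e_3\|\le CL^7K^{3/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: two energy inequalities.}
Let $q(\cdot,\cdot)$ be the bilinear form of $q$. Differentiating and integrating by parts,
\begin{align*}
\tfrac d{dt}\|h\|^2&=-4\Lambda\|h\|^2-2q(g,h)+2\langle h,e_2\rangle+O(L^7K^{5/2}),\\
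\tfrac d{dt}q(g)&=2q(g,h)+2q(g,e_1)+O(L^7K^{5/2}),\\
\tfrac d{dt}\|2\Lambda g+h\|^2&=-4\Lambda q(g)-2q(g,h)+2\langle2\Lambda g+h,e_3\rangle+O(L^7K^{5/2}).
\end{align*}
The error terms have two sources. The first is the endpoint $y=Y$. There $S=2/\pi$, $|g|\le C\ell$, $|g_y|\le CL$ and $|h|\le CK$. So the boundary fluxes are $O(LK)$, and the motion of the endpoint contributes $O(|\dot K|K^2)$. The second is the time dependence of the coefficients of $q$. By \eqref{eq:rough}, it contributes at most
\[
C|\dot K|\,\big(K\|g_y\|^2+K^{-1/3}\|g\|^2\big)\le CL^6K^{5/2}.
\]
The terms $q(g,h)$ cancel in both energies. By \eqref{eq:coerc} and \eqref{eq:e},
\begin{align}
\dot E_1&\le CL^7\big(K^{3/2}E_1^{1/2}+K^{5/2}\big),\label{eq:E1}\\
\dot E_0&\le-4\Lambda E_1+CL^7\big(K^{5/3}E_1^{1/2}+K^{5/2}\big)\le-2\Lambda E_1+CL^{14}K^{17/6}.\label{eq:E0}
\end{align}

\medskip\noindent\textbf{Step 3: there is no first time of equality.}
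Recall that $|\dot K|/K=o(1)$. Suppose that $E_0=K^{2.68}$ at some first time. Then $\Lambda E_1\ge cK^{1/6}E_0$. Since $2.68+\frac16>\frac{17}6$, \eqref{eq:E0} gives $\dot E_0\le-cK^{1/6}E_0$. So $E_0K^{-2.68}$ has negative derivative at that time, a contradiction.

Let $F=E_1+K^{-2/9}E_0$, and suppose that $F=K^{2.47}$ at some first time. Since $2.68-\frac29<2.46$, we have $E_1\ge F/2$. By \eqref{eq:E1} and \eqref{eq:E0},
\[
\dot F\le-cK^{5/18}F+CL^7K^{2.735}+CL^{14}K^{47/18}+o(F).
\]
As $2.47+\frac5{18}>2.747$, the first term dominates. This gives the same contradiction.
\end{proof}

\subsection{Bootstrap Improvement Along Characteristics}\label{sec:char}
Characteristics of \eqref{eq:transport} pass from one neck to the next, so we work on the whole line. In the weights $k,w,w_1,e^{-|y|}$ we replace $|y|$ by $[y]=\operatorname{dist}(y,2Y\Z)$. By symmetry, the bounds on $A$, $N$ and $V_y$ then hold for all $y$. In particular, by \eqref{eq:adm}, \eqref{eq:N} and Lemma \ref{lem:pointwise},
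\begin{equation}\label{eq:Nbounds}
|N|\le C\ell\rho^2w,\qquad |N_y|_{m-1,y}\le CL\ell\rho^2w_1 .
\end{equation}
Fix $t\le T$. For $s\le t$, let $\Xi_s(y)$ be the position at time $s$ of the characteristic through $(y,t)$. Then
\begin{equation}\label{eq:duhamel}
A(y,t)=A_0(\Xi_0(y))+\int_0^tN(\Xi_s(y),s)\,ds .
\end{equation}
We measure elapsed time by $\tau=\log(a(t)/a(s))$. By \eqref{eq:adot} and $a\asymp\rho^2\asymp e^{-2K}$,
\begin{equation}\label{eq:tau}
\begin{gathered}
\rho(s)^2\le4e^{-\tau}\rho(t)^2,\qquad K(s)=K(t)+\tau/2+O(1),\\
\ell(s)\,|ds|\asymp|d\tau|,\qquad t-s\le C\tau/\ell(t).
\end{gathered}
\end{equation}

\begin{proof}[Completion of the proof of Proposition \ref{prop:boot}]
\textbf{Step 1: the flow map.}
A characteristic crosses the region $[y]\le K/2$ around a neck from left to right, with speed at least $cK$, and cannot return to it. Since $u$ is bounded, it needs time at least $c$ to reach the next such region. So $\mu=1+Ke^{-[y]}$ satisfies
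\[
\int_s^t\mu(\Xi_{s'},s')\,ds'\le C(1+t-s).
\]
By \eqref{eq:V}, for $1\le j\le m$ and all $y_1,y_2$,
\[
|\partial_y^jV|\le C\mu,\qquad
|\partial_y^jV(y_1)-\partial_y^jV(y_2)|\le C(\mu(y_1)+\mu(y_2))|y_1-y_2|^{1/2}.
\]
Differentiating $\partial_y\Xi_s=\exp\big(-\int_s^tV_y(\Xi_{s'},s')\,ds'\big)$ repeatedly, we obtain by induction
\begin{equation}\label{eq:flow}
\|\partial_y\Xi_s\|_{C^{m-1,1/2}(\R)}\le Ce^{C(t-s)} .
\end{equation}

\medskip\noindent\textbf{Step 2: the weights.}
We claim that
\begin{equation}\label{eq:wchar}
w(\Xi_s,s)\le Ce^{\tau/4}w(y,t),\qquad w_1(\Xi_s,s)\le Ce^{\tau/4}w_1(y,t).
\end{equation}
If $\tau\ge K(t)^{1/6}$, the first bound follows from \eqref{eq:weights}. Otherwise $K(s)\asymp K(t)$. Since $[y]$ changes with speed at most $CK$, it changes in total by at most $C\ell\tau$. So $w$ changes by a factor at most $C(1+\tau)^{5/2}$.

For the second bound it remains to treat $1/k$. We have $k\asymp\log(4/r)$, and along a characteristic
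\[
\Big|\frac d{ds}\log r\Big|\le\frac{|U|}r+\frac{\rho|\dot\rho|}{r^2}\le Ck .
\]
Hence $k$ changes by a factor at most $Ce^{C(t-s)}$. By \eqref{eq:tau}, any fixed power of $e^{t-s}$ is at most $e^{\tau/4}$ when $K$ is large. This proves \eqref{eq:wchar}.

\medskip\noindent\textbf{Step 3: admissibility improves.}
Insert \eqref{eq:data1} and \eqref{eq:Nbounds} into \eqref{eq:duhamel}. By \eqref{eq:tau}, \eqref{eq:flow}, \eqref{eq:wchar} and the chain rule,
\[
|A|\le C\rho^2w\Big(1+\int_0^\infty e^{-\tau/2}d\tau\Big),\qquad
|A_y|_{m-1,y}\le CL\rho^2w_1\Big(1+\int_0^\infty e^{-\tau/2}d\tau\Big).
\]
Both bounds improve \eqref{eq:adm} by a factor $C/L$.

\medskip\noindent\textbf{Step 4: the neck stays open.}
Take $y=0$ in \eqref{eq:duhamel}. Fix a large constant $B$, and put $\theta=\Lambda(t)(t-s)$. As in Step 3, the times with $\theta>B$ contribute $O(e^{-B/2}a(t))$. So does the initial term if $\Lambda(t)\,t>B$.

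For $\theta\le B$, \eqref{eq:adot}, \eqref{eq:V} and Step 1 give
\[
a(s)=(1+o(1))e^{-\theta}a(t),\qquad \Xi_s(0)=-S_*\theta/\Lambda+o(\ell).
\]
By Lemma \ref{lem:pointwise}, $G=a\,(y+o(\ell))$ when $|y|=O(\ell)$. Since $\frac4\pi S_*=(1+o(1))\Lambda^2$, \eqref{eq:N} yields
\[
N(\Xi_s(0),s)=\Lambda\,a(t)\,(\theta e^{-\theta}+o(1)).
\]
If $\theta_0=\Lambda(t)\,t\le B$, then by \eqref{eq:data} the initial term equals $a(t)((1+\theta_0)e^{-\theta_0}+o(1))$. Now
\[
\int_0^{\theta_0}\theta e^{-\theta}d\theta+(1+\theta_0)e^{-\theta_0}=1 .
\]
In both cases, therefore,
\[
1-\cos\rho=A(0,t)=a(t)\big(1+O(e^{-B/2})+o(1)\big).
\]
Choosing $B$ and then $K$ large gives $0.4<a/\rho^2<0.6$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:merge}}

\begin{proof}
\textbf{Step 1: continuation.}
Under \eqref{eq:boot}, Lemma \ref{lem:geom} and \eqref{eq:sym} give
\begin{equation}\label{eq:graph}
c\rho\le f\le\pi-c\rho,\qquad |f_x|\le C,\qquad |f_{xx}|\le C/\rho .
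\end{equation}
So the graph representation extends past any time up to which \eqref{eq:boot} holds. All quantities in \eqref{eq:boot} are continuous in time by (P). Hence, for small $\rho_0$, Proposition \ref{prop:boot} shows that \eqref{eq:boot} holds until $a$ reaches $a_*(m)$. By \eqref{eq:adot} this takes finite time.

Shift time so that $a=a_*(2)$ at $t=0$, and put $p=\sqrt{\log(1/a)}$. Then $2K=p^2+O(1)$, and \eqref{eq:adot} becomes
\[
-\pi\dot p=1-\frac\nu2p^{-2/3}+O(p^{-1}\log^5p).
\]
Thus the starting time tends to $-\infty$ as $\rho_0\to0$. Integrating backward from $t=0$ gives, uniformly in $\rho_0$ as $t\to-\infty$,
\begin{equation}\label{eq:p}
p=\frac{|t|}\pi-\Big(\frac{3\nu}2+o(1)\Big)\Big(\frac{|t|}\pi\Big)^{1/3},\qquad
\log\rho=-\frac{p^2}2+O(1).
\end{equation}

\medskip\noindent\textbf{Step 2: the geometric bounds.}
The two boundary curves are at vertical distance $2\rho$ at $x=0$. Together with \eqref{eq:graph}, this gives (1).

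The upper bound in (2) is contained in \eqref{eq:graph}. Since $f\asymp r$, we have $f(\pm C_1\rho)\ge2\rho=2f(0)$ for a suitable constant $C_1$. So $f_{xx}\ge c/\rho$ at some point, which gives the lower bound.

By Lemma \ref{lem:geom}, $|\eta|\le C\rho$ and $\|\omega-\bar\omega\|_{L^1}\asymp\int_{-Y}^Y|A|\,dy$. This integral lies between $c\rho^2$ and $CK^2\rho^2$, which gives (3).

\medskip\noindent\textbf{Step 3: the limit.}
On each compact subinterval of $(-\infty,0]$, $\rho$ is bounded below uniformly in $\rho_0$. So the functions $f$ are uniformly bounded in $C^{2,1/2}$ and uniformly Lipschitz in time. Along a sequence $\rho_0\to0$ they converge in $C^2$, locally uniformly in $t\le0$. The vorticities converge in $L^1$ and the velocities converge uniformly. Hence the limit is a bounded solution of \eqref{eq:euler}. It inherits (1)--(3) and the asymptotics of $\rho$ in \eqref{eq:p}.

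Let $m>2$. Proposition \ref{prop:boot} applies to the same approximating solutions as long as $a\le a_*(m)$. By \eqref{eq:p}, this covers all $t\le-t_m$, for some $t_m$ independent of $\rho_0$. So the limit is of class $C^{m,1/2}$ at time $-t_m$, and by (P) at all times. Since $m$ is arbitrary, the limit is smooth.

Finally, replace $f(x,t)$ by $f(-x,-t)$. This is the symmetry $\omega\mapsto\omega(-z_1,z_2,-t)$, and it turns \eqref{eq:p} into \eqref{eq:rate}.
\end{proof}

\section{Optimality of the Rate}\label{sec:optimal}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
We may assume that $\omega(t_n)\to\bar\omega$ in $L^1$ along some sequence $t_n\to\infty$, since otherwise there is nothing to prove. By the conservation laws, $|\omega|=1$ almost everywhere and $\|u\|_{L^2}=\|\bar u\|_{L^2}$.

Put $\xi=\omega-\bar\omega$ and $v=u-\bar u$. Then $|\xi|\le2$ and $\xi\bar\psi\le0$. Expanding the energy gives
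\begin{equation}\label{eq:cas}
\cE:=\int|\bar\psi||\xi|=-\int\bar\psi\xi=\frac12\|v\|_{L^2}^2 .
\end{equation}
By uniqueness, $\cE>0$ at all times. Write $\mathcal B(v_1,v_2)=\int(\curl v_1)\,v_2\cdot\nabla\bar\psi$. Since $\bar u\cdot\nabla\bar\psi=0$ and $\bar\omega\nabla\bar\psi=\nabla|\bar\psi|$, we have
\[
\dot\cE=-\mathcal B(v,v).
\]

\medskip\noindent\textbf{Step 1: what $\cE$ controls on circles.}
In the unit discs around $0$ and $P$, use polar coordinates with radius $e^{-k}$ and angle $\theta$, and let $S=\frac2\pi k$. Set $k=0$ outside the discs. Integrals in $k$ are summed over both discs. We give the formulas at $0$; at $P$ only the sign of $\bar\psi$ changes. By Lemma \ref{lem:cross},
\[
|\bar\psi|\ge\tfrac12\max\{S-C,c\}\,e^{-2k}|\cos2\theta|,\qquad
\partial_\theta\bar\psi=e^{-2k}(S\sin2\theta+O(1)).
\]
Let $\Gamma(k)$ be the integral of $\xi$ over the disc of radius $e^{-k}$, and define
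\[
n=e^{-2k}\!\int|\xi|\,d\theta,\qquad
j=e^{-2k}\!\int\xi\sin2\theta\,d\theta,\qquad
\epsilon=e^{-2k}\!\int|\bar\psi||\xi|\,d\theta .
\]
Then $|\Gamma'|\le n$ and $\int\epsilon\,dk\le\cE$.

On each octant, substitute $s=|\cos2\theta|\in[0,1]$. Since $|\xi|/2\le1$,
\[
\int|\xi||\cos2\theta|\,d\theta\ge\int\frac{|\xi|}2s\,ds
\ge\frac12\Big(\int\frac{|\xi|}2ds\Big)^2=\frac12\Big(\int|\xi||\sin2\theta|\,d\theta\Big)^2 .
\]
As $\xi\bar\psi\le0$, the function $\xi\sin2\theta$ is nonnegative on four octants and nonpositive on the other four. Summing over the four whose sign is that of $j$, we obtain
\[
e^{-4k}\int|\xi||\cos2\theta|\,d\theta\ge j^2/8 .
\]
The left side is also at least $cn^2$, because $|\xi|\le2$ and the zeros of $\cos2\theta$ are simple. Finally, the angular mean of $v\cdot e_\theta$ is $e^k\Gamma/2\pi$. Using \eqref{eq:cas}, we conclude that
\begin{equation}\label{eq:circles}
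S^2j^2\le16(S+C)\epsilon,\qquad \int(1+k)n^2dk\le C\cE,\qquad \int\Gamma^2dk\le4\pi\cE .
\end{equation}

\medskip\noindent\textbf{Step 2: the non-radial velocity is of lower order.}
Let $\chi=\min\{k,1\}$. Put $v^0=\chi\,(e^k\Gamma/2\pi)\,e_\theta$ in the discs and $v^0=0$ outside, and let $v^1=v-v^0$. Both fields are divergence-free, with bounded curl.

In each disc, let $\psi^1$ be $\psi-\bar\psi$ minus its angular mean. On the half-cylinder $k>0$, $-(\partial_k^2+\partial_\theta^2)\psi^1$ equals $e^{-2k}\xi$ minus its angular mean. Multiply by $k\psi^1$ and integrate. Using $\|\psi^1\|_{L^\infty_\theta}\le C\|\partial_\theta\psi^1\|_{L^2_\theta}$, we get
\[
\iint k|\nabla_{k,\theta}\psi^1|^2
\le C\Big(\int kn^2dk\Big)^{1/2}\Big(\iint k|\partial_\theta\psi^1|^2\Big)^{1/2}+C\|v\|_{L^2}^2 .
\]
For $k\ge1$ we have $v^1=\nabla^\perp\psi^1$. Since the Dirichlet integral is conformally invariant, it follows that
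\[
\int_{\T^2}(1+k)|v^1|^2\,dz\le C\cE .
\]
Integration by parts gives $|\mathcal B(v^1,v^1)|=|\int v^1\cdot(\nabla\bar u)v^1|$, which is at most $C\cE$ by Lemma \ref{lem:cross}. Next, $|\curl v^0|=e^{2k}|(\chi\Gamma)'|/2\pi$ and $|\nabla\bar\psi|\le C(1+k)e^{-k}$. By \eqref{eq:circles},
\[
|\mathcal B(v^0,v^1)|\le C\Big(\int(1+k)|(\chi\Gamma)'|^2dk\Big)^{1/2}\cE^{1/2}\le C\cE .
\]
Therefore $\mathcal B(v,v)=\mathcal B(v,v^0)+O(\cE)$.

\medskip\noindent\textbf{Step 3: the maximal speed of the front.}
By Step 1,
\[
|\mathcal B(v,v^0)|\le\frac1{2\pi}\int|\Gamma|\,(S|j|+Cn)\,dk\le\frac1{2\pi}\int|\Gamma|\,S|j|\,dk+C\cE .
\]
Put $\kappa=\frac14\log(1/\cE)$, and consider times at which $\kappa\ge2$. Since $|\Gamma|+|j|\le Ce^{-2k}$, the range $k\ge\kappa+\log\kappa$ contributes at most $C\cE$. On the remaining range we apply the Cauchy--Schwarz inequality and \eqref{eq:circles}:
\[
|\dot\cE|\le\frac1{2\pi}(4\pi\cE)^{1/2}\Big(16\big(\tfrac2\pi(\kappa+\log\kappa)+C\big)\cE\Big)^{1/2}+C\cE
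\le\Big(\frac{4\sqrt{2\kappa}}\pi+C\Big)\cE .
\]
Thus $|\dot\kappa|\le\sqrt{2\kappa}/\pi+C$, and so $\limsup_{t\to\infty}\kappa/t^2\le1/(2\pi^2)$. For every $p>1$,
\[
e^{-2\kappa}\le\|v\|_{L^2}\le C_p\|\xi\|_{L^p}\le C_p\|\xi\|_{L^1}^{1/p}.
\]
Hence the lower limit in the theorem is at least $-p/\pi^2$. Letting $p\downarrow1$ finishes the proof.
\end{proof}

\appendix
\section{Proofs of the Near-Field and Spectral Gap Lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:near}]
The bounds in the supremum norm are immediate. For a real compactly supported density $\varphi$, the derivative of $\int\varphi(s')\log|\beta(s)-\beta(s')|\,ds'$ is the real part of
\[
\mathcal C_\beta\varphi(s)=\beta'(s)\ \mathrm{p.v.}\!\int\frac{\varphi(s')\,ds'}{\beta(s)-\beta(s')}.
\]
We apply this to the real and imaginary parts of $\chi\beta'$.

The Plemelj--Privalov theorem \cite[Chapter 2]{Muskhelishvili} states that the Cauchy singular integral on a smooth arc maps $C^{1/2}$ densities vanishing near the endpoints boundedly into $C^{1/2}$. The bound is uniform for arcs with bounded $C^{1,1/2}$ norm and bounded chord-arc constant. Integration by parts gives
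\[
\big(\mathcal C_\beta\varphi/\beta'\big)'=\mathcal C_\beta\big((\varphi/\beta')'\big).
\]
By induction, $\mathcal C_\beta$ is bounded on $C^{m-1,1/2}$ densities supported in $\operatorname{supp}\chi$. This holds uniformly on the set in the lemma, and also with $M_0$ replaced by $2M_0$.

It remains to prove Lipschitz dependence on $\beta$. Let $\beta_1,\beta_2$ be at a small distance $\delta$ in $C^{m,1/2}$. For each $s$, the function $\zeta\mapsto\mathcal C_{\beta_1+\zeta(\beta_2-\beta_1)}\varphi(s)$ is holomorphic in $|\zeta|<c/\delta$, and the uniform bound holds in this disc. Cauchy's integral formula gives
\[
\|(\mathcal C_{\beta_2}-\mathcal C_{\beta_1})\varphi\|_{C^{m-1,1/2}}\le C\delta\|\varphi\|_{C^{m-1,1/2}} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
Clearly $q(g)\ge c\|g\|_*^2-Cb\|g\|^2$. Taking a convex combination, we see that it suffices to prove
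\[
q(g)+b\,\langle g,\phi\rangle^2/\|\phi\|^2\ge cb\|g\|^2
\]
for some $c>0$ and all large $K$. Suppose that this fails, and pass to the variable $X$ in \eqref{eq:H}. We obtain $K_n\to\infty$ and functions $g_n$ with $g_n(0)=0$ and $\int g_n^2\,dX=1$ such that
\[
\limsup_{n\to\infty}\bigg[\frac8{\pi^2}\int\Big(\Big(1-\frac{b_nX}{K_n}\Big)^2(g_n')^2+(X-\nu)g_n^2\Big)dX+\frac{(\int g_n\Phi)^2}{\int\Phi^2}\bigg]\le0 .
\]
Then $g_n$ is bounded in $H^1$ on bounded intervals, and $\int Xg_n^2\le C$. So a subsequence, extended by zero, converges in $L^2(0,\infty)$ to some $g_\infty$ of norm one with $g_\infty(0)=0$. By lower semicontinuity,
\[
\frac8{\pi^2}\int_0^\infty\big((g_\infty')^2+(X-\nu)g_\infty^2\big)dX+\frac{(\int g_\infty\Phi)^2}{\int\Phi^2}\le0 .
\]
The first term is nonnegative and vanishes only on multiples of the ground state $\Phi$. The second term is positive on nonzero multiples of $\Phi$. This is a contradiction.
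\end{proof}

\end{document}
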